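\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,amsfonts}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\def\RR{\mathbb R}
\def\EL{\mathcal E}
\def\eps{\varepsilon}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vrad}{vrad}
\DeclareMathOperator{\conv}{conv}

\begin{document}

\title[Rounding by Steiner symmetrizations]
{The number of Steiner symmetrizations\\ needed to round a convex body}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every convex body in $\RR^n$ can be brought within a dimension-free
factor of a ball by $\gamma n$ Steiner symmetrizations if, and only if,
$\gamma>1$.
\end{abstract}
\maketitle

Well-chosen Steiner symmetrizations drive every convex body in $\RR^n$
towards a ball. How many are needed to come within a constant factor of
that ball, if the constant may not depend on $n$? Bourgain,
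Lindenstrauss, and Milman obtained a bound of order
$n\log n$~\cite{BLM}. Klartag and Milman proved that $3n$ steps
suffice, and that $3$ can be replaced by any number greater than
$2$~\cite{KM}. On the other hand, a long thin needle requires $n-1$
steps, because any $n-2$ directions leave one of its small widths
unchanged. Later work, such as~\cite{K}, has addressed the dependence
on the accuracy. To our knowledge, the best coefficient of $n$ has only
been known to lie between $1$ and $2$.

We show that the best coefficient is $1$, and that it is not attained.
Let $B$ be the unit ball and $\omega_n$ its volume. Denote by
$\nu(n,D)$ the least number of Steiner symmetrizations that suffices to
transform any given convex body of volume $\omega_n$ into a body $K'$
with $D^{-1}B\subset K'\subset DB$. The directions may depend on the
body.

\begin{thm}[Number of symmetrizations]\label{thm:main}
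There are absolute constants $C$ and $D_0$ such that, for $D\ge D_0$,
\begin{equation}\label{eq:main}
\bigl(1+e^{-CD^2\log D}\bigr)\,n\ \le\ \nu(n,D)\ \le\
\bigl(1+CD^{-1/8}\bigr)\,n\,.
\end{equation}
The upper bound holds for all $n\ge2$, and the lower bound for all
$n\ge n_0(D)$. In particular, there exists $D$ with
$\nu(n,D)\le\gamma n$ for all $n\ge 2$ if and only if $\gamma>1$.
\end{thm}

The model for the upper bound is an ellipsoid, which becomes an exact
ball after symmetrization along a suitable orthonormal basis. For a
general body there are two tasks: to round an approximating ellipsoid,
and to remove the spikes that stick out of it. Each task alone can take
about $n$ steps. We will make the same steps perform both.

Our method comes from the work of Burchard and Chambers on
perimeter~\cite{BC}. They send an auxiliary set through the same
symmetrizations as the given one, and keep track of the volume of the
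Minkowski sum of the two. After $n$ linearly independent directions,
their auxiliary set, a sum of segments, contains a ball. Here the
auxiliary set is an ellipsoid, and we keep track of two Minkowski sums,
one for the outradius and one for the inradius. The lower bound uses
another observation from their proof, that symmetrization moves
segments by orthogonal projection.

Let us fix some terminology. The letters $c$ and $C$ stand for positive
absolute constants that may change from line to line. A {\bf convex
body} is a compact convex set with non-empty interior. It is
{\bf symmetric} if $A=-A$. Ellipsoids are centered at the origin. For a
subspace $E$, we write $P_E$ for the orthogonal projection onto $E$,
and set $B_E=B\cap E$ and $\tau_E=I-2P_E$. Sections and projections are
measured in their own dimension $m$, and their {\bf volume radius} is
$$
\vrad(A)=(\Vol(A)/\omega_m)^{1/m}\,.
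$$
The {\bf outradius} of $A$ is the least $R$ with $A\subset RB$. Sums
and differences of sets are taken pointwise, so that
$K-K=\{x-y:x,y\in K\}$.

The {\bf Steiner symmetrization} $S_uA$ of a convex body is obtained by
sliding each chord parallel to the unit vector $u$ along its line,
until its midpoint lies in $u^\perp$. This operation preserves volume,
convexity, and inclusions, and fixes centered balls. It maps ellipsoids
to ellipsoids and translates to translates. It commutes with
multiplication by non-zero scalars, and with $\tau_E$ whenever
$u\perp E$. The letter $S$ will denote a finite composition of Steiner
symmetrizations. If all its directions lie in $E$, then $S$ acts
separately on each translate of $E$, and hence
\begin{equation}\label{eq:slices}
(SA)\cap E=S(A\cap E)\,,\qquad P_{E^\perp}SA=P_{E^\perp}A\,.
\end{equation}
For arbitrary directions we have the classical inclusion
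\begin{equation}\label{eq:sum}
SA+SQ\ \subset\ S(A+Q)\,,
\end{equation}
see~\cite[Eq.~(2)]{BC}. We will apply the theorem of Klartag and Milman
in subspaces of small dimension, in the following form: For every
convex body $A\subset\RR^m$, $m\ge2$, there is a composition $S$ of
$3m$ symmetrizations with
\begin{equation}\label{eq:KM}
c\,\vrad(A)\,B\ \subset\ SA\ \subset\ C\vrad(A)\,B\,.
\end{equation}

Fix an integer $d$ with $1\le d\le n/16$. For convex bodies
$A,Q\subset\RR^n$, write
$$
A\prec Q\quad\mbox{if}\quad \Vol(A+Q)\le e^{4d}\,\Vol(Q)\,.
$$
The first lemma shows that this relation survives every symmetrization,
and that it yields covering estimates.

\begin{lem}\label{lem:prec}
If $A\prec Q$, then $SA\prec SQ$ for every $S$. If, in addition, $Q$ is
symmetric, then $A$ is covered by at most $e^{4d}$ translates of $2Q$
with centers in $A$, and
\begin{equation}\label{eq:section}
\vrad(A\cap E)\ \le\ 2e^4\vrad(Q\cap E)
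\end{equation}
for every subspace $E$ of dimension at least $d$.
\end{lem}

\begin{proof}
The first claim follows by taking volumes in Eq.~\eqref{eq:sum}. For
the second, choose a maximal family of points $x_i\in A$ such that the
sets $x_i+Q$ are disjoint. These sets lie in $A+Q$, so there are at
most $e^{4d}$ of them. By maximality, the sets $x_i+2Q$ cover $A$. By
the Brunn--Minkowski inequality, each of them meets $E$ in a set of
volume at most $\Vol(2Q\cap E)$, which gives Eq.~\eqref{eq:section}.
\end{proof}

\smallskip
The auxiliary ellipsoid is supplied by Pisier's regular version of
Milman's ellipsoid~\cite[Chapter 7]{P}. Let $\mathcal N(A,Q)$ be the
least number of translates of $Q$ that cover $A$. Pisier's theorem
provides, for every symmetric convex body $L\subset\RR^n$, an ellipsoid
$\EL_0$ with
\begin{equation}\label{eq:Pisier}
\max\{\mathcal N(L,t\EL_0),\,\mathcal N(\EL_0,tL)\}\ \le\ e^{Cn/t}
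\qquad(t\ge1)\,.
\end{equation}

\begin{lem}\label{lem:ellipsoid}
Let $K$ be a convex body of volume $\omega_n$, and let $L=K-K$. There
is an ellipsoid $\EL$ of volume $\omega_n$ such that
$$
L\prec s\EL\quad\mbox{and}\quad \EL\prec sK\,,
\qquad\mbox{where}\ s=C(n/d)^3\,.
$$
\end{lem}

\begin{proof}
We first check that
\begin{equation}\label{eq:RS}
\Vol(K-\theta^2K)\ \le\ (1+\theta)^{2n}\Vol(K)\qquad(\theta>0)\,.
\end{equation}
This is a known consequence of~\cite{AEFO}, and the argument goes back
to Rogers and Shephard. If $z=x-\theta^2y$ with $x,y\in K$, then
$$
x+\theta K\ \subset\ (1+\theta)K\cap\bigl(z+\theta(1+\theta)K\bigr)\,.
$$
Thus the volume of this intersection is at least $\theta^n\Vol(K)$ for
every $z\in K-\theta^2K$. Its integral over $z\in\RR^n$ equals
$\theta^n(1+\theta)^{2n}\Vol(K)^2$, and Eq.~\eqref{eq:RS} follows.

In particular, $1\le\vrad(L)\le4$. By Eq.~\eqref{eq:Pisier} with $t=1$,
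the volume radius of $\EL_0$ lies between two absolute constants. Let
$\EL$ be the dilate of $\EL_0$ of volume $\omega_n$. For $t=Cn/d$ with
$C$ large enough, both $\mathcal N(L,t\EL)$ and $\mathcal N(\EL,tL)$
are at most $e^d$. Set $s=t(n/d)^2$. Then
$$
\Vol(L+s\EL)\ \le\ e^d(1+t/s)^n\Vol(s\EL)\ \le\ e^{2d}\Vol(s\EL)\,.
$$
Using Eq.~\eqref{eq:RS} with $\theta^2=t/(s+t)\le(d/n)^2$, we also find
\begin{align*}
\Vol(\EL+sK)&\ \le\ e^d\Vol\bigl((s+t)K-tK\bigr)\\
&\ \le\ e^d(1+t/s)^n(1+d/n)^{2n}\Vol(sK)\ \le\ e^{4d}\Vol(sK)\,.
\qedhere
\end{align*}
\end{proof}

\smallskip
We next collect some standard facts on symmetrization inside a
subspace; compare~\cite{BLM,KM}. Note that if an ellipsoid $\EL$ is
invariant under $\tau_E$, then its slices parallel to $E$ are dilates
of $\EL\cap E$, centered on $E^\perp$. Symmetrizing in directions from
$E$ then replaces the principal axes in $E$ by those of $S(\EL\cap E)$,
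and does not affect the others.

\begin{lem}\label{lem:round}
Let $E$ be a subspace of dimension $m\ge2$, let $\EL$ be an ellipsoid,
and let $A$ be a symmetric convex body.
\begin{enumerate}
\item[(a)] Symmetrization along some orthonormal basis of $E$ turns
$\EL\cap E$ into a ball.
\item[(b)] Suppose that the directions of $S$ lie in $E$, and that the
last $m$ of them are orthonormal. Then $SK$ is invariant under $\tau_E$
for every convex body $K$, and
$$
P_ESA=S(A\cap E)\,,\qquad (SA)\cap E^\perp=P_{E^\perp}A\,.
$$
\item[(c)] There is such an $S$, with $4m$ steps, for which
$S(\EL\cap E)$ is a ball and
$c\rho B_E\subset S(A\cap E)\subset C\rho B_E$, where
$\rho=\vrad(A\cap E)$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) The volume radius $r$ of $\EL\cap E$ lies between its shortest and
its longest semi-axis. Hence some unit vector $u_1\in E$ has
$ru_1\in\partial\EL$. After symmetrization along $u_1$, this is a
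principal semi-axis, and the section by $E\cap u_1^\perp$ again has
volume radius $r$. Continue inductively in $E\cap u_1^\perp$.

(b) Each of the last $m$ steps creates a reflection symmetry that is
preserved by the following ones. The product of these reflections is
$\tau_E$. Since $SA$ is also convex and symmetric, it contains
$(x\pm\tau_Ex)/2$ together with $x$. Its projections onto $E$ and
$E^\perp$ therefore coincide with its sections, and
Eq.~\eqref{eq:slices} applies.

(c) Apply Eq.~\eqref{eq:KM} to $A\cap E$, and then part (a) to the
resulting image of $\EL\cap E$. The second operation preserves the
inclusions between balls.
\end{proof}

We refer to the operation in part (c) as {\bf rounding} $A$ and $\EL$
in $E$. If $A\prec s\EL$ and $m\ge d$, then by Eq.~\eqref{eq:section}
it produces
\begin{equation}\label{eq:rounded}
P_ESA\ \subset\ Cs\,S(\EL\cap E)\,.
\end{equation}

Coverings give rise to bounded sections and large projections by a
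familiar argument (see~\cite{LPT}), which we include for completeness.

\begin{lem}\label{lem:subspace}
Let $V$ be a Euclidean space with $16d<\dim V\le n$, and let
$A\subset V$ be a convex body.
\begin{enumerate}
\item[(a)] If $A$ is covered by at most $e^{4d}$ unit balls, then there
is a subspace $H$ of dimension $16d$ with
$A\cap H^\perp\subset\sqrt{n/d}\,B_V$.
\item[(b)] If $B_V$ is covered by at most $e^{4d}$ translates $x_i+A$
with $x_i\in B_V$, then there is a subspace $H$ of dimension $16d$ with
$P_{H^\perp}A\supset(2d/n)B_{H^\perp}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $x\neq0$ and a uniformly random subspace $H$ of dimension $k$, the
probability that $|P_Hx|^2\le k|x|^2/(4\dim V)$ is at most
$\exp\bigl(\frac k2(\frac34-\log4)\bigr)$, see~\cite[Lemma 2.2]{DG}.
For $k=16d$ this is less than $e^{-5d}$. In either case we can
therefore choose $H$ so that all the centers $x_i$ satisfy
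$$
|P_Hx_i|\ \ge\ 2\sqrt{d/n}\;|x_i|\,.
$$
In (a), if $x\in A\cap H^\perp$ and $|x-x_i|\le1$, then $|P_Hx_i|\le1$.
Hence $|x|\le1+\frac12\sqrt{n/d}\le\sqrt{n/d}$. In (b), we have
$|P_{H^\perp}x_i|\le1-2d/n$, and so
$$
B_{H^\perp}\ \subset\ (1-2d/n)B_{H^\perp}+P_{H^\perp}A\,.
$$
The claim follows by comparing support functions.
\end{proof}

\smallskip
The section of the ellipsoid by a subspace from
Lemma~\ref{lem:subspace} may have entirely the wrong volume, since the
ellipsoid can be arbitrarily eccentric. The next lemma is what allows
one basis to serve two purposes. It says that a few of the longest and
shortest axes are enough to correct the volume exactly.

\begin{lem}\label{lem:correct}
Let $\EL\subset\RR^n$ be an ellipsoid of volume $\omega_n$, and let
$h,j$ be positive integers with $h^2\ge jn$ and $2h+j<n$. Decompose
$\RR^n=T_+\oplus V\oplus T_-$ along principal axes, where $T_+$ is
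spanned by the $h$ longest and $T_-$ by the $h$ shortest. Let $\EL_1$
be the ellipsoid obtained by replacing the semi-axes in $T_+$, and
those in $T_-$, by their respective geometric means. Then, for every
subspace $F\subset V$ of codimension $j$ in $V$, there is a subspace
$G\subset T_+\oplus T_-$ of dimension $h$ with
$$
\vrad\bigl(\EL_1\cap(F\oplus G)\bigr)=1\,.
$$
\end{lem}

\begin{proof}
Let $a_1\ge\dots\ge a_n$ be the logarithms of the semi-axes of $\EL$,
and set $\sigma(k)=a_1+\dots+a_k$. This function is concave and
vanishes at $k=0$ and $k=n$. If $\Sigma$ is its maximum, then
$$
\frac hn\,\Sigma\ \le\ \sigma(h),\ \sigma(n-h)\ \le\ \Sigma\,.
$$
It follows that $a_{h+1}\le\sigma(h)/h\le\Sigma/h$, and likewise
$a_{n-h}\ge-\sigma(n-h)/h\ge-\Sigma/h$.

For a subspace $E$, set
$v(E)=\log(\Vol(\EL_1\cap E)/\omega_{\dim E})$. The semi-axes of
$\EL_1\cap F$ interlace those of $\EL_1\cap V$. Therefore
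$\xi=v(V)-v(F)$ lies between $ja_{n-h}$ and $ja_{h+1}$, and
$$
|\xi|\ \le\ \frac jh\,\Sigma\ \le\ \frac hn\,\Sigma\,.
$$
Since $v(F\oplus T_\pm)=v(F)+v(T_\pm)$, we obtain
$$
v(F\oplus T_+)=\sigma(n-h)-\xi\ge0\,,\qquad
v(F\oplus T_-)=-\sigma(h)-\xi\le0\,.
$$
The continuous function $G\mapsto v(F\oplus G)$ thus vanishes somewhere
on the connected Grassmannian of $h$-dimensional subspaces of
$T_+\oplus T_-$.
\end{proof}

\begin{thm}[Upper estimate]\label{thm:upper}
Let $n\ge2$ and $0<\eps\le1$. For every convex body $K\subset\RR^n$ of
volume $\omega_n$, there is a composition $S$ of at most $(1+\eps)n$
Steiner symmetrizations such that
$$
c\,\eps^8B\ \subset\ SK\ \subset\ C\eps^{-7}B\,.
$$
\end{thm}

\begin{proof}
Suppose first that $n<10^4\eps^{-2}$. By John's theorem, a translate of
$K$ lies between $\EL$ and $n\EL$ for some ellipsoid $\EL$. Let $S$
consist of the $n$ steps from Lemma~\ref{lem:round}(a), with $E=\RR^n$.
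Then a translate of $SK$ lies between $rB$ and $nrB$, where
$1/n\le r\le1$. Since $SK$ is symmetric, it lies between these balls
itself, and we are done.

Otherwise, set
$$
d=\lfloor10^{-4}\eps^2n\rfloor\,,\qquad j=16d\,,\qquad
h=\bigl\lceil4\sqrt{dn}\,\bigr\rceil\,.
$$
Then $n/d\le C\eps^{-2}$, $h^2\ge jn$, and $j\le h\le\eps n/20$. Take
$L$, $\EL$, and $s$ from Lemma~\ref{lem:ellipsoid}. We proceed in four
stages, applying every symmetrization to all three of $K$, $L$, and
$\EL$. Their images after stage $i$ are denoted by $K_i$, $L_i$, and
$\EL_i$. By Lemma~\ref{lem:prec} and Eq.~\eqref{eq:sum}, the relations
\begin{equation}\label{eq:invariant}
L_i\prec s\EL_i\,,\qquad \EL_i\prec sK_i\,,\qquad K_i-K_i\subset L_i
\end{equation}
hold at every stage, and also after each intermediate step.

In the first stage, decompose $\RR^n=T_+\oplus V\oplus T_-$ as in
Lemma~\ref{lem:correct}. Round $L$ and $\EL$ in $T_+$, and then round
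their images in $T_-$. This takes $8h$ steps and produces the ellipsoid
$\EL_1$ of that lemma. The second rounding does not change projections
onto $T_+$, so Eq.~\eqref{eq:rounded} gives
$$
P_{T_\pm}L_1\ \subset\ Cs\,\EL_1\,.
$$

To prepare the second stage, observe that $P_VL_1$ is covered by at
most $e^{4d}$ translates of $2sP_V\EL_1=2s(\EL_1\cap V)$. Apply
Lemma~\ref{lem:subspace}(a) in the Euclidean structure on $V$ that has
this ellipsoid as its unit ball. We obtain a subspace $F$ of
codimension $j$ in $V$ with
$(P_VL_1)\cap F\subset2s\sqrt{n/d}\;\EL_1$. Adding the three components
of a point shows that
$$
L_1\cap(T_+\oplus F\oplus T_-)\ \subset\ R\,\EL_1\,,\qquad
R=Cs\sqrt{n/d}\,.
$$
By Lemma~\ref{lem:correct}, the subspace on the left contains a
subspace $E$ of dimension $n-h-j$ with $\vrad(\EL_1\cap E)=1$.
Symmetrize along an orthonormal basis of $E$ that turns $\EL_1\cap E$
into $B_E$. By Lemma~\ref{lem:round}(b), these $n-h-j$ steps give
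$$
P_EL_2=S(L_1\cap E)\ \subset\ RB_E\,.
$$
Moreover, $\EL_2$ is invariant under $\tau_E$. Since it has volume
$\omega_n$ and $\EL_2\cap E=B_E$, it follows that
$\vrad(\EL_2\cap E^\perp)=1$.

In the third stage, round $L_2$ and $\EL_2$ in $E^\perp$, using
$4(h+j)$ steps. Then $\EL_3=B$. We have $P_{E^\perp}L_3\subset CsB$ by
Eq.~\eqref{eq:rounded}, and $P_EL_3=P_EL_2$. The body $K_3$ is
invariant under both $\tau_E$ and $\tau_{E^\perp}$, and hence
symmetric. From Eq.~\eqref{eq:invariant} we conclude that
$$
K_3\ \subset\ L_3\ \subset\ CRB\,,\qquad B\prec sK_3\,.
$$

The fourth stage takes care of the inradius. By Lemmas~\ref{lem:prec}
and~\ref{lem:subspace}(b), there is a subspace $H$ of dimension $j$
such that
$$
P_{H^\perp}K_3\ \supset\ \frac{d}{ns}\,B_{H^\perp}\,.
$$
By Eq.~\eqref{eq:section}, $\vrad(K_3\cap H)\ge c/s$. Round $K_3$ and
$B$ in $H$, using $4j$ steps. By Lemma~\ref{lem:round}, the result
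$K_4$ contains both $(c/s)B_H$ and $P_{H^\perp}K_3$. It is convex, and
its outradius is no larger than that of $K_3$. Recalling that
$s=C(n/d)^3$, we arrive at
$$
c\,(d/n)^4B\ \subset\ K_4\ \subset\ C(n/d)^{7/2}B\,.
$$
The total number of steps is $n+11h+7j\le n+18h\le(1+\eps)n$.
\end{proof}

\smallskip
We now turn to the lower bound, where the directions are arbitrary and
need not be orthogonal. We will use Maurey's covering estimate: If $A$
is the convex hull of at most $M$ points of norm at most $R$, then for
every integer $\ell\ge1$,
\begin{equation}\label{eq:Maurey}
\mathcal N\bigl(A,R\ell^{-1/2}B\bigr)\ \le\ \binom{M+\ell-1}{\ell}
\ \le\ \min\bigl\{M,\,e(1+M/\ell)\bigr\}^\ell\,.
\end{equation}
Indeed, every $x\in A$ is the mean of a random vertex, and the average
of $\ell$ independent copies has mean squared distance at most
$R^2/\ell$ from $x$. The next lemma shows that a polytope which can be
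rounded quickly must have a small projection.

\begin{lem}\label{lem:projection}
Let $K\subset\RR^n$ be a symmetric polytope with at most $M$ vertices
that contains $B$. Suppose that $S_{u_{n+k}}\dots S_{u_1}K\subset RB$.
If $m<n$ is an integer with
$$
m\ge k\log(2R)\quad\mbox{and}\quad m\ge\lceil R^2\rceil\log M\,,
$$
then $\vrad(P_FK)\le20e^2R$ for some subspace $F$ of dimension $m$.
\end{lem}

\begin{proof}
Let $F$ be an $m$-dimensional subspace orthogonal to
$u_1,\dots,u_{n-m}$, and set
$$
K'=S_{u_{n-m}}\dots S_{u_1}K\,,\qquad
\Pi=P_{u_{n-m}^\perp}\dots P_{u_1^\perp}\,.
$$
The body $K'$ is symmetric and contains $B$. Since
$P_{u^\perp}A\subset S_uA$ for every convex body $A$, it also contains
$\Pi K$. Note that $P_F\Pi=P_F$.

Let $W$ be the span of the remaining $m+k$ directions, let $w$ be its
dimension, and let $Q=K'\cap W$. By Eq.~\eqref{eq:slices},
$$
P_{W^\perp}K'\subset RB\,,\qquad \vrad(Q)\le R\,.
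$$
Since $Q+B_W\subset2Q$, the packing argument from Lemma~\ref{lem:prec}
covers $Q$ by at most $(2R)^w\le e^m(2R)^m$ balls of radius $2$.

The set $P_{W^\perp}\Pi K$ is the convex hull of at most $M$ points of
norm at most $R$. By Eq.~\eqref{eq:Maurey} with $\ell=\lceil R^2\rceil$,
it is covered by at most $e^m$ unit balls. Split $\Pi K$ into the
corresponding pieces. If $z$ is the difference of two points from one
piece, then $z\in2K'$ and $|P_{W^\perp}z|\le2$. Hence
$P_Wz\in2K'+2B\subset4K'$, and $z\in4Q+2B$. Each piece therefore lies
in a translate of $4Q+2B$. Altogether, $\Pi K$ is covered by at most
$(2e^2R)^m$ balls of radius $10$, and so is $P_F\Pi K=P_FK$.
\end{proof}

\smallskip
We will find a polytope without small projections by adding random
vertices one at a time. To see that the volume grows, consider for a
symmetric convex body $Y\subset\RR^m$ the set
$$
I_\delta(Y)=\bigl\{y\in\RR^m:
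\Vol(\conv(Y,\pm y))\le(1+\delta)\Vol(Y)\bigr\}\,.
$$
This is a symmetric variant of Werner's illumination body~\cite{W}. The
following bound is of the same type as the Orlicz--Petty projection
inequality~\cite{LYZ}; we give a direct proof.

\begin{lem}\label{lem:illum}
If $\delta=e^{-q}$ with $3\le q\le m$, then
$$
\vrad(I_\delta(Y))\ \le\ 4\sqrt{m/q}\;\vrad(Y)\,.
$$
\end{lem}

\begin{proof}
We first show that symmetrizing $Y$ cannot decrease the volume of
$I_\delta(Y)$. Let $x\perp u$, and suppose that $x+tu$ and $x+t'u$ lie
in $I_\delta(Y)$. For $-1\le\tau\le1$, move the chords of $Y$ parallel
to $u$ at constant speeds so that $Y_1=Y$, $Y_0=S_uY$, and $Y_{-1}$ is
the mirror image of $Y$ in $u^\perp$. Set
$$
y_\tau=x+\tfrac12\bigl((t-t')+\tau(t+t')\bigr)u\,.
$$
By a theorem of Rogers and Shephard~\cite{RS}, the volume of the convex
hull of points moving at constant speeds in a common direction is a
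convex function of time. The volume of $\conv(Y_\tau,\pm y_\tau)$ is at
most $(1+\delta)\Vol(Y)$ for $\tau=\pm1$, and hence also for $\tau=0$.
Thus, if $J$ is the cross section of $I_\delta(Y)$ over $x$, then the
cross section of $I_\delta(S_uY)$ contains $\frac12(J-J)$. The measure
of this set is at least that of $J$, which proves the claim.

Next, consider the unit ball of $\RR^m$. Define $\lambda$ by
$(1-\lambda)^m=4\delta$, and note that $\lambda\ge q/(4m)$. Let
$|y|=4\sqrt{m/q}$, so that $\lambda|y|^2\ge4$. If
$1-\lambda\le|x|\le1$ and $x\cdot y\ge0$, then
$$
|(1-\lambda)x+\lambda y|^2\ \ge\ (1-\lambda)^4+4\lambda\ >\ 1\,.
$$
These points $(1-\lambda)x+\lambda y$ lie in $\conv(B,y)\setminus B$
and fill a volume of $2\delta(1-4\delta)\omega_m>\delta\omega_m$. By
continuity and compactness, $I_\delta(Y')$ misses the sphere of radius
$4\sqrt{m/q}$ whenever $Y'$ is close enough to $B$. Being star-shaped,
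it then lies inside that sphere. To finish, scale $Y$ to volume
$\omega_m$, and apply a sequence of symmetrizations along which it
converges to $B$.
\end{proof}

\smallskip
Our example is a random polytope of the kind introduced by
Gluskin~\cite{G1}. Its volume is controlled by the estimate of
Carl--Pajor~\cite{CP} and Gluskin~\cite{G2}: The convex hull of
$M\ge2n$ points in the unit ball of $\RR^n$ has volume radius at most
$C\sqrt{\log(M/n)/n}$.

\begin{lem}\label{lem:polytope}
Let $\eps=e^{-p}$, where $p$ exceeds a sufficiently large absolute
constant. Let $n\ge\eps^{-2}$ and $m=\lceil\sqrt\eps\,n\rceil$. There
is a symmetric polytope $K\subset\RR^n$ with at most $Cpn$ vertices
such that $B\subset K$,
$$
\vrad(K)\le C\sqrt{\log p}\,,\quad\mbox{and}\quad
\vrad(P_FK)\ge c\sqrt p
$$
for every subspace $F$ of dimension $m$.
\end{lem}

\begin{proof}
Let $N=10\lceil p\rceil n$, let $g_1,\dots,g_N$ be independent standard
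Gaussian vectors in $\RR^n$, and set
$$
K=\conv\{\pm\sqrt n\,e_1,\dots,\pm\sqrt n\,e_n,\ \pm g_1,\dots,\pm g_N\}
\ \supset\ B\,.
$$
With probability at least $1-Ne^{-n/2}>1/2$, all $g_i$ have norm at
most $2\sqrt n$. In that case $\vrad(K)\le C\sqrt{\log p}$.

Fix an $m\times n$ matrix $X$ with orthonormal rows. The vectors $Xg_i$
are independent standard Gaussians in $\RR^m$. Consider the increasing
sequence
$$
Y_i=\conv(XB,\pm Xg_1,\dots,\pm Xg_i)\ \subset\ XK
\qquad(0\le i\le N)\,.
$$
Set $t=\sqrt p/40$, $q=p/4$, and $\delta=e^{-q}$. Call an index
$i\ge 1$ {\em slow} if $\vrad(Y_{i-1})\le t$ and
$Xg_i\in I_\delta(Y_{i-1})$. By Lemma~\ref{lem:illum} and the bound
$\omega_m\le(2\pi e/m)^{m/2}$, the conditional probability that $i$ is
slow, given $g_1,\dots,g_{i-1}$, is at most
$$
(2\pi)^{-m/2}\,\omega_m\bigl(4t\sqrt{m/q}\,\bigr)^m
\ \le\ (\sqrt e/5)^m\ \le\ e^{-m}\,.
$$
Suppose that $\vrad(XK)\le t$. Then every index that is not slow
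multiplies the volume by more than $1+\delta$. Since
$m\le2e^{-p/2}n$, the number of such indices is at most
$$
\frac{m\log t}{\log(1+\delta)}\ \le\ 4ne^{-p/4}\log t\ \le\ \frac N2\,.
$$
Hence at least $N/2$ indices are slow. A union bound over their
positions shows that
$$
P\bigl(\vrad(XK)\le t\bigr)\ \le\ 2^Ne^{-mN/2}\ \le\ e^{-mN/4}\,.
$$

The matrices with orthonormal rows contain an $\eps$-net in the
operator norm of cardinality at most $(3/\eps)^{mn}\le e^{2pmn}$. Since
$N/4\ge5pn/2$, we can fix $g_1,\dots,g_N$ of norm at most $2\sqrt n$ so
that $\vrad(X'K)>t$ for every $X'$ in the net.

Finally, let the rows of $X$ be an orthonormal basis of $F$, and choose
$X'$ in the net with $\|X'-X\|\le\eps$. The set $(X'-X)K$ is the convex
hull of at most $Cpn$ points of norm at most $2\eps\sqrt n$. By
Eq.~\eqref{eq:Maurey} with $\ell=\lceil4\eps^2n\rceil$, it is covered
by at most
$$
(Cp\,\eps^{-2})^{5\eps^2n}\ \le\ e^m
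$$
unit balls. Consequently, $X'K\subset XK+(X'-X)K$ is covered by at most
$e^m$ translates of $XK+XB\subset2XK$. It follows that
$t\le2e\vrad(XK)=2e\vrad(P_FK)$.
\end{proof}

\begin{thm}[Lower estimate]\label{thm:lower}
There is an absolute constant $\eps_0>0$ with the following property.
If $0<\eps\le\eps_0$ and $n\ge\eps^{-2}$, then there is a symmetric
convex body in $\RR^n$ of volume $\omega_n$ whose outradius, after any
sequence of at most $(1+\eps)n$ Steiner symmetrizations, is at least
$$
c\,\sqrt{\frac{\log(1/\eps)}{\log\log(1/\eps)}}\;.
$$
\end{thm}

\begin{proof}
Take $p$, $m$, and $K$ from Lemma~\ref{lem:polytope}, and set
$k=\lfloor\eps n\rfloor$. Suppose that at most $n+k$ symmetrizations
move $K$ into $RB$. Further steps do not increase the outradius, so we
may assume that there are exactly $n+k$.

We claim that $R\ge c\sqrt p$. It suffices to consider $R\le\sqrt p$.
Then $k\log(2R)\le m$ for small $\eps$. Since $p\le\frac12\log n$, we
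also have
$$
\lceil R^2\rceil\log(Cpn)\ \le\ C(\log n)^2\ \le\ n^{3/4}\ \le\ m\,.
$$
Lemma~\ref{lem:projection} provides an $m$-dimensional projection of
$K$ with volume radius at most $20e^2R$, and the claim follows from
Lemma~\ref{lem:polytope}. The desired body is $K/\vrad(K)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bound in Eq.~\eqref{eq:main} is Theorem~\ref{thm:upper} with
$\eps=CD^{-1/8}$. The lower bound is Theorem~\ref{thm:lower} with
$\log(1/\eps)=CD^2\log D$, where $C$ is so large that the outradius
given there exceeds $D$. Since $\nu(n,D)$ is non-increasing in $D$, the
last assertion follows from these two bounds.
\end{proof}

\smallskip
Two remarks on the constants are in order. Taking $\eps=n^{-1/2}$ in
Theorem~\ref{thm:lower} shows that even the best choice of $n+\sqrt n$
symmetrizations can leave an outradius of order at least
$\sqrt{\log n/\log\log n}$. Also, the exponents in
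Theorem~\ref{thm:upper} have not been optimized. Our two estimates
determine the coefficient of $n$, but they leave open whether the best
distance from a ball after $(1+\eps)n$ steps grows like a power of
$1/\eps$, like a power of $\log(1/\eps)$, or at some intermediate rate.

\end{document}
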